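\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Z}{\mathcal{Z}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\be}{\mathbf{1}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\fA}{{\mathbb A}}
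\newcommand{\bQ}{\bar{\mathbb Q}}
\newcommand{\bF}{\bar{\mathbb F}}
\newcommand{\ot}{\otimes}

\begin{document}

\title{On formal codegrees of finite tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Frobenius-Perron dimension of a finite tensor category, semisimple or not and in any characteristic, is a cyclotomic integer which generates a Galois invariant ideal. The Frobenius-Perron dimensions of its objects are cyclotomic integers as well. Both facts follow from a theorem on formal codegrees, which we prove by constructing Adams operations for braided finite tensor categories.
\end{abstract}

\maketitle

\section{Introduction}

In this note we remove the assumptions of semisimplicity and of characteristic zero from Ostrik's theorem on formal codegrees \cite{O}.

Let $k$ be an algebraically closed field of any characteristic and let $\C$ be a finite multi-tensor category over $k$, see \cite{EO,EGNO}. We write $X_i$ for its simple objects, $P_i$ for their projective covers, and $K(\C)$ for its Grothendieck ring. Whatever $k$ is, representations of $K(\C)$ are taken over $\bQ\subset\CC$, and $\fA\subset\bQ$ is the ring of algebraic integers. For an irreducible representation $E$ of $K(\C)$ put
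$$\alpha_E=\sum_i\Tr([P_i],E)\,[X_i^*].$$
We call the eigenvalues of $\alpha_E$ on $E$ the {\em formal codegrees} of $E$, and of $\C$. If $X_i^{**}\simeq X_i$ for all $i$ (for instance, if $\C$ is semisimple, pivotal or braided), then $\alpha_E$ acts on $E$ by a scalar $f_E$, see Lemma \ref{alpha}. For a multi-fusion category $f_E$ is the number studied in \cite{O}.

\begin{definition}[\cite{O}]
A {\em $d$-number} is an element $a\in\fA$ such that $\sigma(a)\in a\fA$ for all $\sigma\in\Gal(\bQ/\BQ)$; equivalently, the ideal $a\fA$ is Galois invariant.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $\C$ be a finite multi-tensor category over $k$ and let $E$ be an irreducible representation of $K(\C)$.

{\em (i)} Every formal codegree $f$ of $E$ is a $d$-number, and $f^2$ is a cyclotomic integer.

{\em (ii)} Assume that $E$ has a nonzero formal codegree, or that $\C$ is braided. Then $\Tr([X],E)$ is a cyclotomic integer for every $X\in\C$.
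\end{theorem}

By (ii), if $\alpha_E$ acts by a scalar then this scalar is itself cyclotomic.

For multi-fusion categories in characteristic zero, the $d$-number property is \cite[Theorem 1.2]{O}, and the cyclotomicity is due to Etingof, Nikshych and Ostrik \cite[Theorem 8.51]{ENO}. Both extend to fusion categories of nonzero global dimension in positive characteristic, by the lifting theorem \cite[Theorem 9.3]{ENO}. The proofs rest on the Galois symmetry of the $S$-matrix of the Drinfeld center, so they need the center to be semisimple. As far as we know, Theorem \ref{main} is new for non-semisimple categories, even over $\CC$, and for fusion categories of global dimension zero.

For a finite tensor category the homomorphism $\FPdim$ is a one dimensional representation of $K(\C)$. Its formal codegree is $\FPdim(\C)=\sum_i\FPdim(P_i)\FPdim(X_i)>0$. Hence:

\begin{corollary}\label{FP}
Let $\C$ be a finite tensor category over $k$. Then $\FPdim(\C)$ is a cyclotomic $d$-number, and $\FPdim(X)$ is a cyclotomic integer for every $X\in\C$. \qed
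\end{corollary}

For symmetric $\C$ in characteristic $p$, the last assertion also follows from the fiber functor to a higher Verlinde category constructed in the recent preprint \cite{OAI}.

Some power of a cyclotomic $d$-number is a rational integer times a cyclotomic unit \cite[Corollary 2.10]{O}. So this is true of every formal codegree of a finite multi-tensor category. Next, Calegari, Morrison and Snyder \cite[Theorem 1.0.5]{CMS} listed the real cyclotomic integers in $(2,76/33)$ which are maximal in absolute value among their conjugates. Their list gives:

\begin{corollary}
If $X$ is an object of a finite tensor category over $k$ with $2<\FPdim(X)<76/33$, then $\FPdim(X)$ is one of the numbers
$$\frac{\sqrt3+\sqrt7}2,\quad \sqrt5,\quad 1+2\cos\frac{2\pi}7,\quad \frac{1+\sqrt5}{\sqrt2},\quad \frac{1+\sqrt{13}}2.$$
\end{corollary}

\begin{example}
The rank three based rings $K(2,1,0,2)$, $K(3,2,3,2)$, $K(8,1,8,7)$ and $K(911,463,1799,232)$ of \cite[\S 1]{O} are shown there to violate the $d$-number condition or the cyclotomic condition. By Theorem \ref{main}, none of them is the Grothendieck ring of a fusion category in any characteristic.
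\end{example}

Our substitute for the $S$-matrix is the following result, in which $\zeta=e^{2\pi i/\ell}$.

\begin{theorem}\label{adams}
Let $\B$ be a braided finite multi-tensor category over $k$. For all but finitely many primes $\ell$ there is a unital ring homomorphism
$$\psi:K(\B)\to K(\B)\ot\BZ[\zeta]$$
with the following properties:

{\em (i)} $\psi([V])\equiv[V]^\ell \pmod{1-\zeta}$ for every $V\in\B$;

{\em (ii)} if $P$ is projective, then $\psi([P])$ is a $\BZ[\zeta]$-linear combination of classes of projective objects.
\end{theorem}

The class $\psi([V])$ is the trace of a rotation of $V^{\ot\ell}$. This is Atiyah's construction of Adams operations \cite{A}; traces of rotations also define the Frobenius-Schur indicators of \cite{KSZ,NS}. The difficulty is that for a non-symmetric braiding there is no evident reason for $\psi$ to be multiplicative. We prove that it is by reducing the relevant covers of $M_{0,n+1}$ modulo $\ell$, where the two fixed points of a rotation of order $\ell$ collide.

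Several other ideas are borrowed. The passage from braided categories to local systems on moduli spaces of curves is classical, see \cite{BK}, and \cite{Go} for a recent arithmetic and geometric study of these local systems. The reduction to strata of dimension at most two is a form of Grothendieck's two-level principle \cite{Gr}. The degeneration of a rotation to a translation is that of \cite{SOS}. Deducing cyclotomicity from Frobenius lifts is an argument from the theory of $\Lambda$-rings, see \cite{BdS}.

\begin{remark}
We do not know whether the assumption in Theorem \ref{main} (ii) can be dropped, and we do not bound the conductor of the cyclotomic field involved. The question of \cite[Remark 1.5]{O}, whether the global and Frobenius-Perron dimensions of a fusion category generate the same ideal, is not addressed here.
\end{remark}

\section{Preliminaries}

\subsection{Finite multi-tensor categories}
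Our conventions for duals are those of \cite{EGNO}, so that $\Hom(V\ot U,W)=\Hom(U,{}^*V\ot W)$ and $\Hom(U\ot V,W)=\Hom(U,W\ot V^*)$. The tensor product in $\C$ is biexact, and the projective objects form a tensor ideal and coincide with the injective ones \cite{EO}. Let $Q_i$ be the injective hull of $X_i$. In formulas which take place in a Grothendieck ring or in one of its representations we often write $X$ for $[X]$.

The next two lemmas are standard (compare \cite{EO,FSS,Sh}); we include the proofs to fix the placement of duals.

\begin{lemma}\label{omega}
{\em (i)} For any $V\in\C$ we have in $K(\C)\ot K(\C)$
\begin{align}
\sum_i X_i^*V\ot P_i&=\sum_iX_i^*\ot VP_i,\label{inner}\\
\sum_i VX_i^*\ot P_i&=\sum_iX_i^*\ot P_i\,{}^{**}V.\label{outer}
\end{align}

{\em (ii)} There is an object $D=D_\C$ such that $[D]$ is a unit of finite order in $K(\C)$ and $[Q_i]=[{}^{**}P_i][D]$ for all $i$.
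\end{lemma}

\begin{proof}
(i) The multiplicity of $X_j^*$ in $X_i^*\ot V=({}^*V\ot X_i)^*$ is
$$\dim\Hom(P_j,{}^*V\ot X_i)=\dim\Hom(V\ot P_j,X_i),$$
which is the multiplicity of $P_i$ as a summand of $V\ot P_j$. This gives \eqref{inner}. For \eqref{outer} use $\Hom(P_j,X_i\ot{}^*V)=\Hom(P_j\ot{}^{**}V,X_i)$ in the same way.

(ii) Let $\nu$ be the Nakayama functor. It is right exact and satisfies $\Hom(P,Y)^*=\Hom(Y,\nu P)$ for projective $P$, so $\nu P_i=Q_i$. It is an equivalence, because projective objects are injective. The adjunctions give $\nu(V\ot P)\simeq{}^{**}V\ot\nu P$, naturally in $V$ and $P$. Taking a projective presentation of $\be$, we get $\nu V\simeq{}^{**}V\ot D$ with $D=\nu\be$. Thus $-\ot D$ is an equivalence, and right multiplication by $[D]$ permutes the basis of $K(\C)$.
\end{proof}

The Drinfeld center $\Z(\C)$ is a braided finite multi-tensor category \cite{EO}. The forgetful functor $F:\Z(\C)\to\C$ has a right adjoint $I$, and $FI(X)$ is the end $\int_YY\ot X\ot Y^*$, see \cite{Sh}.

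\begin{lemma}\label{indres}
For any $X\in\C$ we have $[FI(X)]=\sum_i[P_i][X][X_i^*]$.
\end{lemma}

\begin{proof}
The object $FI(X)$ is the image of $\int_YY\boxtimes Y^*\in\C\boxtimes\C$ under the exact functor $U\boxtimes W\mapsto U\ot X\ot W$. The projective cover of $X_j\boxtimes X_i^*$ is $P_j\boxtimes Q_i^*$, and
$$\Hom\Big(P_j\boxtimes Q_i^*,\int_YY\boxtimes Y^*\Big)=\int_Y\Hom(P_j,Y)\ot\Hom(P_i,Y)^*=\Hom(P_j,P_i)$$
by the Yoneda lemma. So the class of $\int_YY\boxtimes Y^*$ is $\sum_i[P_i]\ot[X_i^*]$.
\end{proof}

\subsection{Formal codegrees}
Let $E$ be an irreducible representation of $K(\C)$ and let $A\in\End(E)$ be the operator by which $\alpha_E$ acts.

\begin{lemma}\label{alpha}
For $m\in\End(E)$ and $V\in\C$ we have in $\End(E)$
$$\sum_i\Tr(P_im)X_i^*=Am,\qquad \sum_iP_i\,m\,X_i^*=\Tr(mA)\id_E,\qquad VA=A\,{}^{**}V.$$
In particular $A$ is a scalar if $X_i^{**}\simeq X_i$ for all $i$.
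\end{lemma}

\begin{proof}
Let $\omega\in\End(E)\ot\End(E)$ be the image of $\sum_iX_i^*\ot P_i$, and let $\tau=\sum e_{ab}\ot e_{ba}$ be the flip. The image of $K(\C)$ spans $\End(E)$, so by \eqref{inner} the element $\omega\tau$ commutes with $1\ot\End(E)$. Hence $\omega=\sum A'e_{ab}\ot e_{ba}$ for some $A'\in\End(E)$. This gives the first two formulas with $A'$ in place of $A$, and taking $m=\id_E$ in the first one shows that $A'=A$. The third formula follows from \eqref{outer}.
\end{proof}

\subsection{Braids}\label{braids}
Let $PB_n$ be the pure braid group. Label $n$ distinct points of $\CC$ by objects of a braided monoidal category. A loop of such configurations, which may permute points carrying the same label, gives an automorphism of the tensor product of the labels. Up to isomorphism, this object with its automorphism depends only on the free homotopy class of the loop.

The {\em full twist} is the rigid rotation through $2\pi$. It is central, and it acts on $Y_1\ot\dots\ot Y_n$ as the product of the double braidings of $Y_1\ot\dots\ot Y_{j-1}$ with $Y_j$, $2\le j\le n$. These double braidings commute with each other.

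\subsection{\'Etale covers}\label{covers}
Fix a prime $\ell$ and let $\O\subset\bQ$ be the valuation ring of a place above $\ell$. For an $\O$-scheme $Z$ of finite presentation let $Z_\eta$ and $Z_s$ be its generic and special fibers. By a {\em cover} we mean a finite \'etale cover, unless it is called branched. Covers of $Z_\eta$ are the same as finite topological covers of $Z(\CC)$. We say that a cover of $Z_\eta$ {\em extends} if it is the generic fiber of a cover of $Z$.

We use the following facts. They apply to $\O$ because it is a filtered union of strictly henselian discrete valuation rings.

(a) If $Z$ is smooth over $\O$, then restriction of covers from $Z$ to $Z_\eta$ is fully faithful. Components and quotients of a cover which extends also extend \cite[V, 8.2]{SGA1}.

(b) If $Z$ is proper over $\O$, then restriction of covers from $Z$ to $Z_s$ is an equivalence \cite[XII, 5.9 bis]{SGA4}. If $Z$ is smooth and proper, then a cover of $Z_\eta$ whose monodromy group has order prime to $\ell$ extends \cite[X, 3.9]{SGA1}.

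(c) Covers satisfy effective descent along finite surjective morphisms \cite[IX, 4.7]{SGA1}.

(d) (Lefschetz theorem.) On a smooth projective variety of dimension at least $3$ over an algebraically closed field, restriction of covers to the support of an ample effective divisor is an equivalence \cite[XII, 3.5]{SGA2}.

(e) (Abhyankar's lemma.) Let $C$ be a smooth curve over $\O$ and consider a cover of the complement of finitely many disjoint sections. \'Etale locally along a section $t=0$, the normalization of $C$ in this cover is a disjoint union of schemes $s^e=t$ with $\ell\nmid e$ \cite[XIII, \S 5]{SGA1}.

\subsection{Moduli of points on a line}\label{moduli}
For $n\ge3$ let $M=M_{0,n+1}$ be the $\O$-scheme of $n$-tuples of distinct points $z_1,\dots,z_n$ of the affine line modulo affine transformations. The group $\pi_1(M(\CC))$ is the quotient of $PB_n$ by the full twist.

The compactification $\bar M=\bar M_{0,n+1}$ is smooth and projective over $\O$, and its boundary is a relative simple normal crossings divisor \cite{Kn}. The boundary components $D_S$ are indexed by the subsets $S\subset\{1,\dots,n\}$ with $2\le|S|<n$. Along $D_S$ the points in $S$ collide, and a small loop around $D_S$ is a full twist of these points. The order of the function
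\begin{equation}\label{ratio}
(z_i-z_j)/(z_{i'}-z_{j'})\qquad(i\ne j,\ i'\ne j')
\end{equation}
along $D_S$ is $\epsilon_S(i,j)-\epsilon_S(i',j')$, where $\epsilon_S(i,j)$ is $1$ if $i,j\in S$ and $0$ otherwise.

The divisors $D_{S_1},\dots,D_{S_r}$ meet if and only if the sets $S_a$ are pairwise nested or disjoint. In this case the sets $S_a$, the singletons and the whole set form a rooted tree. Let $v$ run over the $S_a$ and the whole set, and let $k_v\ge2$ be the number of children of $v$. The {\em stratum} $\bigcap_aD_{S_a}$ is $\prod_v\bar M_{0,k_v+1}$, and it has dimension $\sum_v(k_v-2)$. Take a punctured tubular neighborhood of the open part of this stratum. The image of its fundamental group in $\pi_1(M(\CC))$ is generated by commuting copies of the groups $PB_{k_v}$, where $PB_{k_v}$ braids the children of $v$, each treated as a single cable.

Finally, the cross-ratios embed $\bar M_{0,m}$ into a product of projective lines \cite{GHP}. The sum of the pullbacks of the divisors $\{0,1,\infty\}$ is therefore ample, and its support is the boundary. Consequently the boundary of every stratum of positive dimension is the support of an effective divisor which is ample over $\O$.

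\section{Proofs}

\subsection{Key Lemma}
Let $E$ and $A$ be as in Lemma \ref{alpha}. The image of $K(\Z(\C))$ in $K(\C)$ is central, so it acts on $E$ through a homomorphism $\chi:K(\Z(\C))\to\bQ$. Let $f_\chi$ be the formal codegree of $\chi$. The following statement extends \cite[Lemma 3.1]{O}, and the computation follows the one given there.

\begin{lemma}\label{key}
We have $A^2D_\C=\chi(D_{\Z(\C)})f_\chi\id_E$ in $\End(E)$.
\end{lemma}

\begin{proof}
Let $Y$ run over the simple objects of $\Z(\C)$, with injective hulls $Q_Y$. Since $F$ is exact, $I(Q_i)$ is injective. By adjunction it contains $Q_Y$ with multiplicity $[F(Y):X_i]$. Hence
$$\sum_Y[F(Y^*)][F(Q_Y)]=\sum_i[X_i^*][FI(Q_i)].$$
Double duality is trivial on $K(\Z(\C))$. So by Lemma \ref{omega} (ii) the left side acts on $E$ by the scalar $\chi(D_{\Z(\C)})f_\chi$.

By Lemmas \ref{omega}, \ref{indres} and \ref{alpha}, the class $[FI(Q_i)]$ acts on $E$ by the scalar
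$$\Tr(Q_iA)=\Tr(A\,{}^{**}P_i\,D_\C)=\Tr(P_iAD_\C).$$
Thus the right side acts as $\sum_i\Tr(P_iAD_\C)X_i^*=A^2D_\C$.
\end{proof}

\subsection{Reduction of Theorem \ref{main} to the braided case}
Assume that Theorem \ref{main} holds for $\Z(\C)$. Then $\chi$ takes values in the maximal cyclotomic field $\BQ^{ab}$, and $f_\chi$ is a cyclotomic $d$-number.

By Lemma \ref{key} and Lemma \ref{omega} (ii), the square of any eigenvalue $f$ of $A$ is $f_\chi$ times a root of unity. So $f^2$ is a cyclotomic $d$-number. If $f\ne0$, then for every $\sigma\in\Gal(\bQ/\BQ)$ the number $(\sigma(f)/f)^2$ is integral, and hence so is $\sigma(f)/f$. This proves (i).

Now let $A\ne0$. By Lemmas \ref{indres} and \ref{alpha} we have $\Tr(XA)=\chi([I(X)])\in\BQ^{ab}$ for all $X\in\C$. Thus the nonzero matrix coefficient $x\mapsto\Tr(xA)$ of $E$ is also a matrix coefficient of the conjugate of $E$ by any element of $\Gal(\bQ/\BQ^{ab})$. Non-isomorphic irreducible representations have no nonzero matrix coefficient in common. So all these conjugates are isomorphic to $E$, and $\Tr([X],E)\in\BQ^{ab}$. This trace is integral because $K(\C)$ has finite rank over $\BZ$. This proves (ii).

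\subsection{Proof of Theorem \ref{main} in the braided case}
Let $\C$ be braided. Here we assume Theorem \ref{adams}, which is proved in the remaining subsections. The ring $K=K(\C)$ is commutative, so its irreducible representations are the homomorphisms $\chi:K\to\bQ$, which we call characters. We extend characters and the maps $\psi$ linearly to $K\ot\bQ$. For $\sigma\in\Gal(\bQ/\BQ)$ let $\chi^\sigma$ be the character which equals $\sigma\circ\chi$ on $K$. Let $L$ be the field generated by the sets $\chi(K)$; it is a finite Galois extension of $\BQ$.

Let $\ell$ be a prime for which $\psi$ exists, which is unramified in $L$, and such that distinct characters remain distinct modulo every prime of $\fA$ above $\ell$. This excludes only finitely many $\ell$. Let $\mathfrak L$ be a prime of $\fA$ above $\ell$ and let $\sigma\in\Gal(L/\BQ)$ be its Frobenius element. Since $1-\zeta\in\mathfrak L$, for every $\chi$ and $V$ we have
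$$\chi(\psi(V))\equiv\chi(V)^\ell\equiv\chi^\sigma(V)\pmod{\mathfrak L}.$$
As $\chi\circ\psi$ is a character, it follows that
\begin{equation}\label{frob}
\chi\circ\psi=\chi^\sigma\quad\text{for all }\chi.
\end{equation}
The left side does not involve $\mathfrak L$. So the Frobenius conjugacy class of $\ell$ consists of one element. By Chebotarev's theorem every $\sigma\in\Gal(L/\BQ)$ arises in this way. Hence $\Gal(L/\BQ)$ is abelian, and $L$ lies in a cyclotomic field by the Kronecker-Weber theorem. This proves the cyclotomicity assertions. It also shows that for each $\sigma$ there is a map $\psi$ satisfying \eqref{frob}.

It remains to show that a nonzero $f_\chi$ is a $d$-number. By \eqref{inner} we have $\alpha_\chi x=\chi(x)\alpha_\chi$ for $x\in K$. Therefore
$$e_\chi=\frac{\alpha_\chi}{f_\chi}=\sum_i\frac{\chi(P_i)}{f_\chi}[X_i^*]$$
is an idempotent on which $\chi$ equals $1$ and all other characters vanish. These conditions determine it uniquely. Let $\mathfrak j_\chi\subset\fA$ be the ideal generated by the numbers $\chi(P_i)$. Let $\mathfrak c_\chi$ be the fractional ideal generated by the coordinates of $e_\chi$. Both are finitely generated and nonzero, hence invertible, and
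$$f_\chi\fA=\mathfrak j_\chi\mathfrak c_\chi^{-1}.$$
The same applies to $\chi^\sigma$, since $f_{\chi^\sigma}=\sigma(f_\chi)\ne0$.

Take $\psi$ as in \eqref{frob}. By Theorem \ref{adams} (ii) we have $\chi^\sigma(P_i)=\chi(\psi(P_i))\in\mathfrak j_\chi$, so $\mathfrak j_{\chi^\sigma}\subset\mathfrak j_\chi$. Further, $\psi(e_{\chi^\sigma})$ is an idempotent, and by \eqref{frob} all characters take the same values on it as on $e_\chi$. So it equals $e_\chi$. The matrix of $\psi$ is integral, hence $\mathfrak c_\chi\subset\mathfrak c_{\chi^\sigma}$. The two inclusions give
$$\sigma(f_\chi)\fA=\mathfrak j_{\chi^\sigma}\mathfrak c_{\chi^\sigma}^{-1}\subset\mathfrak j_\chi\mathfrak c_\chi^{-1}=f_\chi\fA.$$
Thus $f_\chi$ is a $d$-number. \qed

\subsection{Reduction of Theorem \ref{adams} to the case $k=\bF_p$}\label{spec}
Realize $\B$ as the category of finite dimensional modules over a basic algebra $H=\bigoplus_ike_i\oplus J$. Here the $e_i$ are orthogonal primitive idempotents and $J$ is the radical. The tensor product has the form
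$$X\ot Y=T\ot_{H\ot H}(X\ot_kY)$$
for a finite dimensional bimodule $T$. This bimodule is projective as a right $H\ot H$-module, because the tensor product is biexact \cite[Proposition 1.11.2]{EGNO}. It is projective as a left $H$-module, because products of projective objects are projective. The associativity, unit and braiding constraints are isomorphisms between finite dimensional bimodules built from $H$, $T$ and $\be$. The axioms are finitely many equalities between their composites.

All these data are defined over a finitely generated subring $R\subset k$. After enlarging $R$ we may assume that:
\begin{itemize}
\item $H_R=\bigoplus Re_i\oplus J_R$, where $J_R$ is a nilpotent ideal;
\item $H_R$, $J_R$, $T_R$ and $\be_R$ are free over $R$, and $T_R$ is projective on each side;
\item the constraints are isomorphisms over $R$ and satisfy the axioms.
\end{itemize}
The multiplicities $[P_i:X_m]$ and $[X_i\ot X_j:X_m]$ are the ranks of the projective $R$-modules
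$$e_mH_Re_i\qquad\text{and}\qquad e_mT_R\ot_{H_R\ot H_R}(R_i\ot R_j),$$
where $R_i$ is the rank one module attached to $e_i$.

The residue fields of $R$ at maximal ideals are finite, so there is a homomorphism $R\to\bF_p$ for some prime $p$. Base change along it gives a finite $\bF_p$-linear abelian braided monoidal category. Its tensor product is biexact, products of its projective objects are projective, and it has the same Grothendieck ring and the same classes $[P_i]$ as $\B$. We replace $\B$ by this category. Rigidity will not be used again.

From now on every finitely generated group of automorphisms of an object of $\B$ is finite, since it is a finitely generated group of matrices over $\bF_p$. Let $P$ be a projective generator and let $N$ be the order of the image of $PB_4$ in $\Aut(P^{\ot4})$.

\begin{lemma}\label{N}
For $m\le4$ and any objects $Y_1,\dots,Y_m$, the image of $PB_m$ in $\Aut(Y_1\ot\dots\ot Y_m)$ has order dividing $N$. For any $m$, the full twist acts on $Y_1\ot\dots\ot Y_m$ with order dividing $N$.
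\end{lemma}

\begin{proof}
Each $Y_i$ is a quotient of a sum of copies of $P$. By exactness and naturality, $Y_1\ot\dots\ot Y_4$ is a $PB_4$-equivariant quotient of a sum of copies of $P^{\ot4}$. For $m<4$ add factors $\be$. The last assertion follows from the case $m=2$ and \S\ref{braids}.
\end{proof}

For the rest of the paper $\ell$ is a prime not dividing $pN$, and $c$ is an integer with $c\equiv1\pmod\ell$ and $c\equiv0\pmod N$.

\subsection{Good reduction}
Let $n\ge3$ and $Y_1,\dots,Y_n\in\B$. Let $\Pi$ be the image of $PB_n$ in $\Aut(Y_1\ot\dots\ot Y_n)$, divided by the subgroup generated by the image of the full twist. The surjection $\pi_1(M(\CC))\to\Pi$ defines a Galois cover $M'\to M_\eta$. The order of $\Pi$ may well be divisible by $\ell$.

\begin{proposition}\label{good}
The cover $M'\to M_\eta$ extends to a cover of $M$.
\end{proposition}

\begin{proof}
{\em Step 1: removing the ramification.} Let $\tilde M$ be the normalization of $\bar M$ in the field obtained by adjoining $N$-th roots of all the functions \eqref{ratio}. It is finite over $\bar M$, and it is \'etale over $M$ because $N$ is invertible in $\O$.

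Consider a point of $\bar M$ lying on exactly the divisors $D_{S_1},\dots,D_{S_r}$, with local equations $t_1,\dots,t_r$. Near this point each function \eqref{ratio} is a unit times a Laurent monomial in the $t_a$. Each $t_a$ occurs as such a monomial: choose $i,j$ in different children of $S_a$, and $i',j'$ in different children of its parent. So \'etale locally $\tilde M$ is a disjoint union of copies of the scheme $s_1^N=t_1,\dots,s_r^N=t_r$. Thus $\tilde M$ is smooth and projective over $\O$, and its reduced boundary is a relative simple normal crossings divisor.

By Lemma \ref{N} the monodromy of $M'$ around each $D_S$ has order dividing $N$. So the pullback of $M'$ prolongs to a cover $\tilde M'$ of the whole of $\tilde M_\eta$.

By a {\em stratum} of $\tilde M$ we mean $\tilde M$ itself or a connected component of an intersection of boundary divisors. A stratum $Z$ is smooth and projective over $\O$, and it is finite over a stratum of $\bar M$ of the same dimension. We show, by induction on the relative dimension of $Z$, that the restriction of $\tilde M'$ to $Z_\eta$ extends to $Z$.

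{\em Step 2: dimension at most $2$.} The fundamental group of a punctured tubular neighborhood of the open part of $Z(\CC)$ surjects onto $\pi_1(Z(\CC))$. So by \S\ref{moduli} the monodromy group of $\tilde M'$ over $Z_\eta$ lies in a subgroup of $\Pi$ generated by commuting images of groups $PB_{k_v}$. Since $\sum_v(k_v-2)\le2$, all $k_v$ are at most $4$. The group $PB_{k_v}$ acts through its action on a tensor product of $k_v$ objects, each of which is a product of some of the $Y_i$. By Lemma \ref{N} its image has order dividing $N$. Hence the monodromy group has order prime to $\ell$, and \S\ref{covers} (b) applies.

{\em Step 3: dimension at least $3$.} The boundary $\partial Z$ is a union of strata $Z_a$ of smaller dimension, and by induction the cover extends to each of them. The double and triple intersections of the $Z_a$ are smooth over $\O$. So by \S\ref{covers} (a) the gluing isomorphisms on the generic fibers extend uniquely and satisfy the cocycle condition. By \S\ref{covers} (c) we obtain a cover of $\partial Z$ whose generic fiber is the restriction of $\tilde M'$.

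By \S\ref{moduli}, $\partial Z$ is the support of an effective divisor which is ample over $\O$. Apply \S\ref{covers} (d) to $Z_s$, and apply \S\ref{covers} (b) to $Z$ and $\partial Z$. We find that our cover of $\partial Z$ is the restriction of a cover $Z'$ of $Z$. The covers $Z'_\eta$ and $\tilde M'|_{Z_\eta}$ agree on $\partial Z_\eta$. So they are isomorphic, by \S\ref{covers} (d) applied to $Z_\eta$. This completes the induction.

In particular $\tilde M'$ extends to a cover of $\tilde M$. The part of this cover lying over $M$ is a cover of $M$, and $M'$ is a quotient of its generic fiber. So $M'$ extends by \S\ref{covers} (a).
\end{proof}

\subsection{Comparison of two rotations}
Let $V,X\in\B$. Put $\ell$ points labelled $V$ at the roots of $z^\ell=e^{2\pi it}$, $0\le t\le1$. This loop defines an automorphism $\delta_V$ of $V^{\ot\ell}$. Adding a point labelled $X$ at the origin, we get an automorphism $\beta_{X,V}$ of $X\ot V^{\ot\ell}$, natural in $X$. If instead we put $X$ at a distant point, we get $\id_X\ot\delta_V$. The $\ell$-th powers of $\delta_V$ and $\beta_{X,V}$ are full twists, so by Lemma \ref{N}
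$$\delta_V^{\ell N}=\id,\qquad\beta_{X,V}^{\ell N}=\id.$$

\begin{proposition}\label{conj}
The automorphisms $\beta_{X,V}^c$ and $\id_X\ot\delta_V^c$ are conjugate in $\Aut(X\ot V^{\ot\ell})$.
\end{proposition}

\begin{proof}
Let $U=\{(x,w)\in\CC\times\CC^\times:x^\ell\ne w\}$. It parametrizes the configurations with $X$ at $x$ and $V$ at the roots of $z^\ell=w$. Let $G$ be the image of
$$\pi_1(U)\to\Aut(X\ot V^{\ot\ell})\times\BZ/\ell,$$
where the second component is the winding number of $w$. Let $\beta,\delta\in G$ be the images of the two loops above, defined up to conjugacy. Both map to $1\in\BZ/\ell$.

The group $\CC^\times$ acts on $U$ by $(x,w)\mapsto(\lambda x,\lambda^\ell w)$. A generic orbit represents the full twist. Its image $\theta\in G$ is central, maps to $0\in\BZ/\ell$, and satisfies $\theta^N=1$. The quotient of $U$ is the line with coordinate $y=x^\ell/w$, punctured at $1$, with an orbifold point of order $\ell$ at $0$. So $\bar G=G/\langle\theta\rangle$ is the Galois group of a connected branched cover $C\to\BP^1_y$ over $\bQ$, branched at most at $0,1,\infty$. The stabilizers of the points above $0$ are the conjugates of $\langle\bar\beta\rangle$. The stabilizers of the points above $\infty$ are the conjugates of $\langle\bar\delta\rangle$.

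The subcover corresponding to $\bar G\to\BZ/\ell$ is the $x$-line, with $y=x^\ell$. Away from $\infty$ and the $\ell$-th roots of unity, $C\to\BP^1_x$ is a component of the pullback of the cover $M'$ attached to the $\ell+1$ objects $X,V,\dots,V$, under the map $x\mapsto(x,1,\zeta,\dots,\zeta^{\ell-1})$.

We change the coordinate to
$$u=\frac{x-1}{\zeta-1}.$$
The point $x=\zeta^j$ becomes $u_j=1+\zeta+\dots+\zeta^{j-1}$, which is congruent to $j$ modulo the maximal ideal of $\O$. Hence $u_0,\dots,u_{\ell-1},\infty$ are disjoint sections of the projective line $\BP^1_\O$ with coordinate $u$, and our map extends to a morphism from their complement to $M$. Let $\tilde C$ be the normalization of $\BP^1_\O$ in $C$. By Proposition \ref{good} it is \'etale over $\BP^1_\O$ away from these sections. By \S\ref{covers} (e), specialization is then a bijection from the points of $C$ above $\infty$ to the points of $\tilde C_s$ above $\infty$.

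The rotation $x\mapsto\zeta x$ reads $u\mapsto\zeta u+1$, which is an automorphism of $\BP^1_\O$. So $\bar G$ acts on $\tilde C$, and the bijection is $\bar G$-equivariant. Now $\bar\beta$ fixes a point of $C$ above $x=0$, that is, above $u=1/(1-\zeta)$. This value of $u$ specializes to $\infty$. Therefore $\bar\beta$ fixes a point of $\tilde C_s$ above $\infty$, and hence a point of $C$ above $\infty$.

It follows that $g\beta g^{-1}=\delta^m\theta^j$ for some $g\in G$ and $m,j\in\BZ$. Projecting to $\BZ/\ell$ gives $m\equiv1\pmod\ell$. Since $\theta^c=1$ and $\ell N$ divides $(m-1)c$, we conclude that $g\beta^cg^{-1}=\delta^c$.
\end{proof}

\subsection{Proof of Theorem \ref{adams}}
Fix a primitive $\ell$-th root of unity $\xi\in\bF_p$. For an object $W$ with an automorphism $r$ such that $r^\ell=\id$, put
$$\tr(W,r)=\sum_{j=0}^{\ell-1}\zeta^j\,[\ker(r-\xi^j)]\in K(\B)\ot\BZ[\zeta].$$
The object $W$ is the direct sum of these kernels. So $\tr$ is additive on $r$-equivariant short exact sequences and multiplicative on tensor products. It vanishes if $W$ is a sum of $\ell$ objects permuted cyclically by $r$, since then all the kernels are isomorphic. Define
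$$\psi(V)=\tr(V^{\ot\ell},\delta_V^c).$$
Clearly $\psi(\be)=1$ and $\psi(V)\equiv[V]^\ell\pmod{1-\zeta}$. If $V$ is projective, then so are the summands of $V^{\ot\ell}$, which gives (ii). It remains to check that $\psi$ is additive and multiplicative.

Let $0\to V'\to V\to V''\to0$ be exact. The induced filtration of $V^{\ot\ell}$ is stable under braids. Its associated graded object is $(V'\oplus V'')^{\ot\ell}$ with the usual braid action. The automorphism $\delta^c$ permutes the $2^\ell$ summands of this object by cyclic shift. All orbits other than $V'^{\ot\ell}$ and $V''^{\ot\ell}$ have length $\ell$. Hence $\psi(V)=\psi(V')+\psi(V'')$, and $\psi$ descends to $K(\B)$.

Now let $V,W\in\B$ and let $a\ne b$ be nonzero complex numbers. Put $V$ at the roots of $z^\ell=ae^{2\pi it}$ and $W$ at the roots of $z^\ell=be^{2\pi it}$. The free homotopy class of this loop does not depend on $(a,b)$. Let $\gamma$ be the corresponding automorphism. Then $\gamma^\ell$ is a full twist, so $(\gamma^c)^\ell=\id$. We compute the trace of $\gamma^c$ in two ways.

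First let $b$ be close to $a$. The points form $\ell$ close pairs, which we regard as points labelled $V\ot W$. Let $\Theta\subset\Aut((V\ot W)^{\ot\ell})$ be the group generated by the double braidings within the $\ell$ pairs. It is abelian of exponent dividing $N$, and it is normalized by $d=\delta_{V\ot W}$. The loops defining $\gamma$ and $d$ move the pairs along the same paths and differ only in the rotation of the individual pairs. So $\gamma\in d\Theta$ and $\gamma^c\in d^c\Theta$. Both $\gamma^c$ and $d^c$ generate Sylow $\ell$-subgroups of $\langle d^c\rangle\Theta$, and they agree modulo $\Theta$. Hence they are conjugate, and the trace of $\gamma^c$ is $\psi(V\ot W)$.

Next let $|a|$ be much smaller than $|b|$. Then $\gamma$ is the product of the commuting automorphisms $\delta_V\ot\id$ and $\beta_{V^{\ot\ell},W}$ of $V^{\ot\ell}\ot W^{\ot\ell}$. Let $V_j=\ker(\delta_V^c-\xi^j)\subset V^{\ot\ell}$. By the naturality of $\beta$ and Proposition \ref{conj}, the trace of $\gamma^c$ is
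$$\sum_j\zeta^j\tr(V_j\ot W^{\ot\ell},\beta_{V_j,W}^c)=\sum_j\zeta^j[V_j]\,\psi(W)=\psi(V)\psi(W).$$
Thus $\psi(V\ot W)=\psi(V)\psi(W)$. This proves Theorem \ref{adams}, and with it Theorem \ref{main}. \qed

\end{document}
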